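\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\maj}{maj}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\wt}{wt}

\title[Minuscule weights and partition identities]{Minuscule weights and partition identities of Schur and Rogers--Ramanujan type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We read the Corteel--Lovejoy generalization of Schur's theorem as a statement about the major index, and replace the chain underlying it by a periodic poset. This attaches a partition identity of Rogers--Ramanujan type to every minuscule weight of a simply laced root system. Types $A_4$ and $D_5$ give the Rogers--Ramanujan, G\"ollnitz--Gordon and little G\"ollnitz identities. Type $E_6$ gives one gap condition whose nine initial conditions generate exactly the nine Kanade--Russell products associated with $A_9^{(2)}$, including the six asymmetric ones. Type $E_7$ gives twenty-eight new identities modulo $18$.
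\end{abstract}
\maketitle

\section{Introduction}

The Rogers--Ramanujan identities and Schur's theorem of 1926 both equate partitions defined by gap conditions with partitions defined by congruences. Following the approach of Alladi and Gordon \cite{AG}, Corteel and Lovejoy \cite{CL} extended Schur's theorem to any number of primary colors. We use the notation
$$
(a;q)_\infty=\prod_{k\ge0}(1-aq^k),\qquad [r_1,\dots,r_k]_m=(q^{r_1};q^m)_\infty\cdots(q^{r_k};q^m)_\infty .
$$

\begin{theorem}[Corteel--Lovejoy]\label{CL}
Consider partitions $\lambda_1>\dots>\lambda_s$ in which $\lambda_i$ is colored by a nonempty set $S_i\subseteq\{1,\dots,n\}$. Require $\lambda_s\ge|S_s|$ and $\lambda_i-\lambda_{i+1}\ge|S_i|$, the latter inequality being strict if $\max S_i<\min S_{i+1}$. If $y_r$ marks the number of colors containing $r$, the generating function is $\prod_{r=1}^n(-y_rq;q)_\infty$.
\end{theorem}

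One would like to know where such theorems come from and how to find the next one. Characters of standard modules of affine Lie algebras account for many of them, but their principal specializations are symmetric products: the residues $j$ and $-j$ occur equally often. Many known identities lack this symmetry. Besides the little G\"ollnitz identities \cite{Go}, a prominent example is due to Kanade and Russell \cite{KR}. Starting from three level $2$ characters of $A_9^{(2)}$, they found nine identities modulo $12$ by computer search, six of them asymmetric. These were proved analytically by Bringmann, Jennings-Shaffer and Mahlburg \cite{BJM} and by Rosengren \cite{Ro}. As far as we know, no structural reason for this list of nine products has been given.

In this paper we give one construction which contains Theorem \ref{CL}, produces all of these products, and continues beyond them. Let $\Phi$ be an irreducible root system of type $A$, $D$ or $E$ and rank at least $2$, with Coxeter number $h$ and affine Dynkin diagram $\Gamma$. A nonzero weight $\mu$, not necessarily dominant, is \emph{minuscule} if $\mu(\alpha)\in\{0,\pm1\}$ for all $\alpha\in\Phi$. Let $\nu_j(\mu)$ be the number of roots $\alpha\in\Phi$ with $\mu(\alpha)=1$ and height congruent to $j$ modulo $h$, and put
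\begin{equation}\label{Pi}
\Pi_\mu(q)=\prod_{j=1}^{h-1}(q^j;q^h)_\infty^{\,1-\nu_j(\mu)} .
\end{equation}

To describe the other side, call a periodic sequence $(\kappa_x)_{x\in\Z}$ of vertices of $\Gamma$ a \emph{minuscule word} if every vertex occurs and, between two consecutive occurrences of any vertex, there are exactly two occurrences of its neighbors. Let $\prec$ be the partial order on $\Z$ generated by the relations $x\prec y$, where $x<y$ and $\kappa_x,\kappa_y$ are equal or adjacent. An \emph{ideal} is a set $I\subset\Z$ which is downward closed for $\prec$ and differs from $\Z_{\le0}$ in finitely many elements. The words ``minimal'' and ``maximal'' will refer to $\prec$, while $\min$ and $\max$ refer to the usual order. For the simple root $\alpha_i$ at the vertex $i$ of $\Gamma$, set
$$
\mu_I(\alpha_i)=\begin{cases}
1,&\text{if $\Z\setminus I$ has a minimal element $x$ with $\kappa_x=i$},\\
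-1,&\text{if $I$ has a maximal element $x$ with $\kappa_x=i$},\\
0,&\text{otherwise.}\end{cases}
$$
We shall see that $\mu_I$ is a minuscule weight, and that every minuscule weight arises in this way. Having fixed $I$, we regard an ideal $J\supsetneq I$ as a \emph{part} of size $|J\setminus I|$ and color $\mu_J$. The size and the color determine $J$.

\begin{theorem}\label{main}
Let $I$ be an ideal of a minuscule word. Consider the colored partitions whose parts form a chain $I=J_0\subsetneq J_1\subsetneq\dots\subsetneq J_s$ such that, with $J_{s+1}=\Z$,
\begin{equation}\label{cond}
\max(J_k\setminus J_{k-1})>\min(J_{k+1}\setminus J_k)\qquad(1\le k\le s).
\end{equation}
Their generating function is $\Pi_{\mu_I}(q)$.
\end{theorem}

These are gap conditions in the usual sense. There are finitely many colors, the conditions are periodic and involve at most three consecutive parts, and they do not link parts that are far apart. They are also preserved when a part is deleted. For the root systems $A_4\subset D_5\subset E_6\subset E_7$ they reduce to conditions on two consecutive parts. The first two give the Rogers--Ramanujan identities and the four identities of G\"ollnitz and Gordon modulo $8$. The $27$ weights of $E_6$ give the following.

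\begin{theorem}\label{E6}
Fix a row of the table below. Consider partitions $\lambda_1>\dots>\lambda_s$ in which parts congruent to $r$ modulo $4$ may be overlined, the smallest part is not one of those listed, and
$$
\lambda_k-\lambda_{k+1}\ge\begin{cases}
8,&\text{if both parts are overlined},\\
4,&\text{if exactly one is overlined},\\
3,&\text{if neither is overlined and }\lambda_k\equiv r-1\pmod 4,\\
2,&\text{otherwise.}\end{cases}
$$
Their generating function is the product in that row.
$$
\renewcommand{\arraystretch}{1.25}
\begin{array}{c|l|l|c}
r&\text{excluded}&\text{product}&(i,j)\\ \hline
0&\text{none}&1/[1,4,6,8,11]_{12}&(1,1)\\
0&1&[6]_{12}/[2,3,4,8,9,10]_{12}&(2,0)\\
0&1,2,3,\overline4&1/[4,5,6,7,8]_{12}&(0,2)\\
1&\overline1&1/[1,4,5,9,11]_{12}&(1,0)\\
1&1&1/[1,5,7,8,9]_{12}&(0,1)\\
2&\text{none}&[3]_{12}/[1,2,5,6,9,10]_{12}&(0,0)\\
2&1,\overline2&[9]_{12}/[2,3,6,7,10,11]_{12}&(2,2)\\
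3&\text{none}&1/[1,3,7,8,11]_{12}&(2,1)\\
3&1,2,\overline3&1/[3,4,5,7,11]_{12}&(1,2)
\end{array}
$$
\end{theorem}

The last column is a label used in the proof. The nine products are precisely those of Kanade and Russell, as listed in the introduction of \cite{Ro}. Our gap condition is different from theirs. For example, in the third row the partitions of $12$ are $(12)$, $(\overline{12})$, $(8,4)$, $(\overline8,4)$, while the product counts $(8,4)$, $(7,5)$, $(6,6)$, $(4,4,4)$.

The $56$ weights of $E_7$ lead to new products. Write $ab$ for a pair of integers $1\le a<b\le8$. Our nineteen colors are the pairs with $b-a\ge3$, together with $57,67,68,78$. Say that $cd$ \emph{repels} $ab$ if
$$
d=8\text{ and }a=1,\qquad\text{or}\qquad cd=78\text{ and }a=2,\qquad\text{or}\qquad cd=67\text{ and }ab=14 .
$$
Define
\begin{align*}
\Delta(ab,cd)&=\begin{cases}
0,&\text{if $c\le4$, $a>c$, and either $b>d$, or $b=d$ and $a\ge6$},\\
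0,&\text{if $cd=67$ and $ab\in\{68,78\}$},\\
2,&\text{if $cd$ repels $ab$},\\
1,&\text{otherwise},\end{cases}\\
\Delta_0(ab,uv)&=\begin{cases}
0,&\text{if $b>v$ and $a\ge u$, or if $b=v$ and $a>\max(u,5)$},\\
2,&\text{if $uv$ repels $ab$},\\
1,&\text{otherwise}.\end{cases}
\end{align*}

\begin{theorem}\label{E7}
Fix $1\le u<v\le8$. Consider partitions $\lambda_1>\dots>\lambda_s$ in the nineteen colors, where the part $\lambda_k$, of color $a_kb_k$, has the form
$$
\lambda_k=9t_k+a_k+b_k-u-v\qquad(t_k\in\Z),
$$
and where $t_k-t_{k+1}\ge\Delta(a_kb_k,a_{k+1}b_{k+1})$ and $t_s\ge\Delta_0(a_sb_s,uv)$. Their generating function is
$$
\frac{[1,2,\dots,17]_{18}}{\prod_k[k-u,\,k-v]_{18}\ \prod_{k<l}[9-u-v-k-l]_{18}} .
$$
Here $k$ and $l$ run over $\{1,\dots,8\}\setminus\{u,v\}$, and each entry is replaced by its least positive residue modulo $18$.
\end{theorem}

For $uv=56$ the product generates the partitions into parts congruent to $1$, $2$, $5$, $6$, $7$, $11$, $13$, $14$, $15$ or $16$ modulo $18$. There are eight such partitions of $7$, and the eight colored partitions of $7$ are
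$$
(7_{18}),\ (7_{27}),\ (7_{36}),\ (6_{17},1_{57}),\ (6_{26},1_{57}),\ (5_{25},2_{58}),\ (5_{16},2_{67}),\ (5_{25},2_{67}).
$$

Our proofs draw on several known ideas. The posets $(\Z,\prec)$ are the full heaps of Green \cite{Gr}. In type $A$ their order-reversing maps are cylindric partitions, whose product formula is due to Borodin \cite{Bo}. These were connected with Rogers--Ramanujan identities by Foda and Welsh \cite{FW} and by Corteel and Welsh \cite{CW}. Kur\c{s}ung\"oz and \"Omr\"uuzun Seyrek \cite{KO} split a cylindric partition into an ordinary partition and a partition into distinct colored parts, so the type $A$ case of Theorem \ref{main} is essentially theirs. For the spin weights of type $D$ one obtains the doubled shifted plane partitions of Han and Xiong \cite{HX}. Bridges and Uncu \cite{BU} deduced from these the analytic forms of the identities modulo $8$. What we add is the uniform partition theorem, the identities of types $E_6$ and $E_7$, and the identification of the Kanade--Russell products.

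In Section 2 we describe the basic bijection and apply it to Theorem \ref{CL} and the Rogers--Ramanujan identities. Theorem \ref{main} is proved in Section 3, and Theorems \ref{E6} and \ref{E7} in Section 4. Section 5 collects further consequences.

\section{Two basic cases}

In this section $\prec$ may be any partial order on $\Z$ such that $x\prec y$ implies $x<y$. Fix an ideal $I$. A \emph{filling} is a finitely supported map $\pi:\Z\setminus I\to\Z_{\ge0}$ with $\pi(x)\ge\pi(y)$ whenever $x\prec y$. Its size is $\sum\pi(x)$. We assume that there are finitely many fillings of each size, and let $f_I(q)$ be their generating function.

Adjoin letters $y_n<\dots<y_1$, all larger than every integer. An \emph{arrangement} is a sequence $w=w_1w_2\cdots$ with the following properties. It consists of finitely many letters and of the elements of $\Z\setminus I$, each of these occurring once. It has $x$ before $y$ whenever $x\prec y$. Finally, it has finitely many \emph{descents}, that is, positions $k$ with $w_k\ge w_{k+1}$. Let $\maj w$ be the sum of the descents and $y^w$ the product of the letters of $w$. The next lemma is the classical sorting argument of MacMahon and Stanley \cite{St}.

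\begin{lemma}\label{sort}
We have $\displaystyle\sum_w y^wq^{\maj w}=(q;q)_\infty\,f_I(q)\prod_{r=1}^n(-y_rq;q)_\infty$.
\end{lemma}

\noindent{\bf Proof.} Start with a filling $\pi$ and $n$ partitions into distinct parts.

$\bullet$ {\bf Step 1.} Give each $x\notin I$ the value $\pi(x)$. For each part of the $r$th partition, take a copy of $y_r$ with that part as its value.

$\bullet$ {\bf Step 2.} List these symbols by decreasing value, putting symbols of equal value in increasing order. We get an arrangement $w$ and values $v_1\ge v_2\ge\cdots$ which are eventually zero, with $v_k>v_{k+1}$ at every descent $k$.

$\bullet$ {\bf Step 3.} For each descent $k$, subtract $1$ from $v_1,\dots,v_k$. This removes $\maj w$ in total and leaves an ordinary partition.

Conversely, given any arrangement and any ordinary partition, undo Step 3. Symbols of equal value then form a strictly increasing block of $w$. Hence equal letters have different values, and the infinite block of value zero contains no letter. The values of the integers form a filling. The steps are therefore a bijection, and the lemma follows because ordinary partitions are generated by $1/(q;q)_\infty$. \qed

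\medskip
For our first case let $\prec$ be the usual order. Fillings are ordinary partitions, so $(q;q)_\infty f_I(q)=1$. Let $\lambda_1>\dots>\lambda_s$ be the descents of $w$. The increasing run that ends at position $\lambda_i$ consists of some integers followed by a nonempty set of letters $\{y_r:r\in S_i\}$. Its length is therefore at least $|S_i|$. If $i<s$ and the length is exactly $|S_i|$, the run begins with $y_{\max S_i}$. The previous run ends with $y_{\min S_{i+1}}$, so there is a descent between them just when $\min S_{i+1}\le\max S_i$. The pairs $(\lambda_i,S_i)$ determine $w$ and are otherwise unrestricted. Thus Lemma \ref{sort} becomes Theorem \ref{CL}.

For our second case take $n=0$, and let $x\prec y$ mean $y-x\ge2$. If $I=\Z_{\le0}$, an arrangement is obtained from $1,2,3,\dots$ by exchanging some disjoint pairs $k,k+1$. Each exchange creates the descent $k$, so the descent sets are the partitions whose parts differ by at least $2$. If $I=\Z_{\le-1}\cup\{1\}$, the first entry is forced and the part $1$ is excluded. This order comes from the minuscule word $\kappa_x=x\bmod5$ on the pentagon in which $i$ is adjacent to $i\pm2$, the affine diagram of $A_4$. For the two ideals $(\nu_1,\dots,\nu_4)$ is $(2,1,1,2)$ and $(1,2,2,1)$. Here, then, Theorem \ref{main} is the pair of Rogers--Ramanujan identities.

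To prove Theorem \ref{main} in general we need to compute $f_I(q)$ for every minuscule word.

\section{Proof of Theorem \ref{main}}

We recall some standard facts \cite{Kac}. Let $Q=\bigoplus_{i\in\Gamma}\Z\alpha_i$, and let $Q^+$ consist of its elements with nonnegative coefficients. The height $\hgt$ is the sum of the coefficients. The Cartan matrix defines a positive semidefinite form on $Q$ with radical $\Z\delta$, where $\delta$ has positive coefficients and height $h$. The quotient $Q/\Z\delta$ is the root lattice of $\Phi$. The group $W$ is generated by the reflections $s_i\gamma=\gamma-(\gamma,\alpha_i)\alpha_i$. The real roots are the images of the simple roots under $W$, and they are the elements $\alpha+k\delta$ with $\alpha\in\Phi$ and $k\in\Z$. The reflection $s_i$ permutes the positive real roots other than $\alpha_i$.

Fix a minuscule word and extend each $\mu_I$ linearly to $Q$. For ideals $I$ and $J$ put
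$$
\gamma(I,J)=\sum_{x\in J\setminus I}\alpha_{\kappa_x}-\sum_{x\in I\setminus J}\alpha_{\kappa_x}.
$$
The occurrences of a vertex form a chain. Hence $I$ and $\gamma(I,J)$ determine $J$, and $J\supseteq I$ if and only if $\gamma(I,J)\in Q^+$. In particular there are finitely many fillings of each size.

Define an ideal $I^i$ as follows. If $\mu_I(\alpha_i)=1$, add to $I$ the minimal element of $\Z\setminus I$ with vertex $i$. If $\mu_I(\alpha_i)=-1$, remove the maximal element of $I$ with vertex $i$. Otherwise let $I^i=I$. In all cases $\gamma(I,I^i)=\mu_I(\alpha_i)\alpha_i$.

\begin{lemma}\label{weights}
Let $I$ and $J$ be ideals and let $\gamma=\gamma(I,J)$.
\begin{enumerate}
\item[(i)] $\mu_{I^i}=\mu_I\circ s_i$.
\item[(ii)] $\mu_J=\mu_I-(\gamma,\cdot\,)$ and $\mu_I(\gamma)=\frac12(\gamma,\gamma)$.
\item[(iii)] $\mu_I(\delta)=0$, and the $\mu_I$ form one Weyl orbit of minuscule weights. Every such orbit comes from some minuscule word.
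\item[(iv)] For every $k\ge1$ there is an ideal $K$ with $\gamma(I,K)=k\delta$.
\end{enumerate}
\end{lemma}

\noindent{\bf Proof.} Consider the two occurrences of neighbors of $j$ that lie between the last $j$ in $I$ and the first $j$ outside $I$. The first $j$ outside $I$ is minimal in $\Z\setminus I$ exactly when both lie in $I$. The last $j$ in $I$ is maximal exactly when neither does. So $\mu_I(\alpha_j)+1$ is the number of these two occurrences that lie in $I$.

Now add to $I$ a minimal element $x$ of $\Z\setminus I$ with $\kappa_x=i$. The value at $\alpha_i$ drops from $1$ to $-1$. If $j$ is adjacent to $i$, the occurrences of $j$ in $I$ are exactly those before $x$, so the value at $\alpha_j$ rises by $1$. The other values are unchanged. This gives (i) when $\mu_I(\alpha_i)=1$. The case $-1$ follows on exchanging $I$ and $I^i$, and the case $0$ is trivial.

We can pass from $I$ to $J$, through $I\cap J$, one element at a time. The first formula of (ii) follows from (i). For the second, suppose that it holds for $J$ and that $\mu_J(\alpha_i)=\eps=\pm1$. Then $(\gamma,\alpha_i)=\mu_I(\alpha_i)-\eps$, so
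$$
\tfrac12(\gamma+\eps\alpha_i,\gamma+\eps\alpha_i)=\mu_I(\gamma)+\eps(\mu_I(\alpha_i)-\eps)+1=\mu_I(\gamma+\eps\alpha_i),
$$
and it holds for $J^i$.

It follows that the $\mu_I$ form one $W$-orbit. They take values in $\{0,\pm1\}$ on simple roots, hence on all real roots. Since $\alpha_i+k\delta$ is a real root for every $k$, this forces $\mu_I(\delta)=0$. Also $\mu_I\ne0$, because $\Z\setminus I$ has a minimal element.

Conversely, let $\mu$ be a minuscule weight, viewed as a function on $Q$ vanishing at $\delta$. As $\delta$ has positive coefficients, $\mu(\alpha_i)=1$ for some $i$. Record $i$, replace $\mu$ by $\mu\circ s_i=\mu-(\alpha_i,\cdot\,)$, and repeat. The orbit is finite, so some weight recurs. Repeat periodically the vertices recorded along this cycle. Their simple roots sum to a positive multiple of $\delta$, so every vertex occurs. Between consecutive occurrences of $i$ the value at $\alpha_i$ climbs from $-1$ to $1$, by one for each occurrence of a neighbor. The word is thus minuscule, and the weights in the cycle are those of the ideals $\Z_{\le x}$. This proves (iii).

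For (iv) we show that each real root $\beta$ has the following property: whenever $\mu_I(\beta)=1$, there is an ideal $K$ with $\gamma(I,K)=\beta$. Simple roots have it. Suppose that $\beta$ has it and that $\mu_I(s_i\beta)=1$. By (i) there is a $K$ with $\gamma(I^i,K)=\beta$. By (ii), $\mu_K(\alpha_i)=-\mu_I(\alpha_i)-(\beta,\alpha_i)$, and so
$$
\gamma(I,K^i)=\mu_I(\alpha_i)\alpha_i+\beta+\mu_K(\alpha_i)\alpha_i=s_i\beta .
$$
Hence every real root has the property. Choose $i$ with $\mu_I(\alpha_i)=1$ and apply this to $I^i$ and $\delta-\alpha_i$. We obtain (iv) for $k=1$, and iteration gives the rest. \qed

\medskip
By (ii), two ideals of the same color differ by a multiple of $\delta$. This justifies the statement that a part is determined by its size and color.

For a filling $\pi$ put $\wt\pi=\sum_x\pi(x)\alpha_{\kappa_x}$, and let $F_I=\sum_\pi z^{\wt\pi}$, a power series in the variables $z^{\alpha_i}$. Let $N_I$ be the set of positive real roots $\beta$ with $\mu_I(\beta)=1$. The following formula is an affine counterpart of the Peterson--Proctor hook formula (see \cite{NO}), and contains the cylindric and doubled shifted formulas of \cite{Bo,HX}. Step 1 of the proof is the piecewise linear reflection familiar from Pak's proof of the hook length formula \cite{Pak}.

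\begin{proposition}\label{hook}
$\displaystyle F_I=\prod_{k\ge1}\frac1{1-z^{k\delta}}\prod_{\beta\in N_I}\frac1{1-z^\beta}$.
\end{proposition}

\noindent{\bf Proof.} Let $W$ act on formal sums by $wz^\gamma=z^{w\gamma}$, and put
$$R_I=F_I\prod_{\beta\in N_I}(1-z^\beta).$$

$\bullet$ {\bf Step 1.} Fix $i$ with $\mu_I(\alpha_i)\ge0$, and let $p_1<p_2<\cdots$ be the occurrences of $i$ outside $I$. Given $\pi$, let $U_k\ge L_k$ be its values at the two occurrences of neighbors of $i$ between $p_k$ and $p_{k+1}$. If $\mu_I(\alpha_i)=0$, exactly one occurrence of a neighbor lies outside $I$ and before $p_1$, and we let $L_0$ be its value. If $\mu_I(\alpha_i)=1$ there is none, and we put $L_0=\infty$. When all other values are held fixed, the conditions on the $\pi(p_k)$ are just
$$
L_{k-1}\ge\pi(p_k)\ge U_k\qquad(k\ge1).
$$
Let $T$ be the sum of the values of $\pi$ at all occurrences of neighbors of $i$. The reflection $s_i$ changes only the coefficient of $\alpha_i$ in $\wt\pi$, replacing $\sum\pi(p_k)$ by $T-\sum\pi(p_k)$.

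If $\mu_I(\alpha_i)=0$, replace each $\pi(p_k)$ by $L_{k-1}+U_k-\pi(p_k)$. This is an involution on fillings which applies $s_i$ to the weight. Hence $F_I=s_iF_I$.

If $\mu_I(\alpha_i)=1$, make the same replacement for $k\ge2$, delete $p_1$, and record $m=\pi(p_1)-U_1$. This is a bijection onto the pairs $(\pi',m)$, where $\pi'$ is a filling for $I^i$ and $m\ge0$. Since
$$
\sum_{k\ge2}\pi'(p_k)=T-\sum_{k\ge1}\pi(p_k)+m,
$$
we have $\wt\pi=s_i(\wt\pi')+m\alpha_i$. Hence $F_I=(1-z^{\alpha_i})^{-1}s_iF_{I^i}$.

$\bullet$ {\bf Step 2.} By Lemma \ref{weights}(i), we have $N_I=s_iN_I$ in the first case and $N_I=\{\alpha_i\}\sqcup s_iN_{I^i}$ in the second. In both cases
\begin{equation}\label{inv}
R_I=s_iR_{I^i}.
\end{equation}
The multiplications are legitimate because $s_i$ sends the exponents in each factor of $R_{I^i}$ into $Q^+$. Exchanging $I$ and $I^i$ shows that \eqref{inv} also holds when $\mu_I(\alpha_i)=-1$.

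$\bullet$ {\bf Step 3.} Suppose that $z^\gamma$ occurs in $R_I$. Iterating \eqref{inv}, we find that $w\gamma\in Q^+$ for all $w\in W$. Applying $s_i$ and then the reflection in $\delta-\alpha_i$ sends $\gamma$ to $\gamma-(\gamma,\alpha_i)\delta$. So $\gamma-k(\gamma,\alpha_i)\delta\in Q^+$ for all $k\in\Z$, and $(\gamma,\alpha_i)=0$. This holds for every $i$, so $\gamma\in\Z\delta$.

$\bullet$ {\bf Step 4.} Give $z^\gamma$ the degree $\mu_I(\gamma)$. By Step 3, $R_I$ is homogeneous of degree $0$. A filling is the same thing as the nested sequence of ideals $K_m=I\cup\{x:\pi(x)\ge m\}$, $m\ge1$, and $\wt\pi=\sum_m\gamma(I,K_m)$. By Lemma \ref{weights}(ii) its degree is nonnegative, and is zero exactly when every $\gamma(I,K_m)$ is a multiple of $\delta$. By Lemma \ref{weights}(iv) there is exactly one ideal for each positive multiple, and these ideals form a chain. The part of $F_I$ of degree $0$ is therefore $\prod_k(1-z^{k\delta})^{-1}$. Each $z^\beta$ with $\beta\in N_I$ has degree $1$, so this is also the part of $R_I$ of degree $0$, that is, $R_I$ itself. \qed

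\medskip
We can now finish the proof of Theorem \ref{main}. Put $z^\gamma=q^{\hgt\gamma}$. For $\alpha\in\Phi$, the heights of the positive roots $\alpha+k\delta$ are the positive integers congruent to $\hgt\alpha$ modulo $h$, and $\hgt\alpha$ is not divisible by $h$. Thus Proposition \ref{hook} gives
\begin{equation}\label{spec}
(q;q)_\infty f_I(q)=\Pi_{\mu_I}(q).
\end{equation}
By Lemma \ref{sort} with $n=0$, this equals $\sum_wq^{\maj w}$. Given $w$, let $J_k$ consist of $I$ and the entries of $w$ up to its $k$th descent. These are ideals, they satisfy \eqref{cond}, and $\sum_k|J_k\setminus I|=\maj w$. Conversely, given a chain satisfying \eqref{cond}, list $J_1\setminus J_0,\dots,J_{s+1}\setminus J_s$ in turn, each in increasing order. The result is an arrangement whose descents are exactly the numbers $|J_k\setminus I|$, $1\le k\le s$. The two maps are inverse to each other. \qed

\section{Proofs of Theorems \ref{E6} and \ref{E7}}

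We first show how \eqref{cond} can separate into conditions on two parts. For an ideal $J$, let $A(J)$ be the set of maximal elements of $J$ that exceed $\min(\Z\setminus J)$. Let $B(J)$ be the set of minimal elements of $\Z\setminus J$ that are less than $\max J$. Both sets are empty if $J$ is an initial segment $\Z_{\le x}$. Otherwise $\max J\in A(J)$ and $\min(\Z\setminus J)\in B(J)$.

\begin{lemma}\label{two}
Suppose that for every ideal $J$, at least one of $A(J)$ and $B(J)$ has at most one element. Then a chain satisfies \eqref{cond} if and only if $J_k\setminus J_{k-1}$ meets $A(J_k)$ for $1\le k\le s$, and meets $B(J_{k-1})$ for $2\le k\le s$.
\end{lemma}

\noindent{\bf Proof.} The element $x=\max(J_k\setminus J_{k-1})$ is maximal in $J_k$, and $y=\min(J_{k+1}\setminus J_k)$ is minimal in $\Z\setminus J_k$. So $J_k\setminus J_{k-1}$ meets $A(J_k)$ exactly when $x\in A(J_k)$, and $J_{k+1}\setminus J_k$ meets $B(J_k)$ exactly when $y\in B(J_k)$. Both hold if $x>y$. Conversely, if both hold, then by hypothesis $x=\max J_k$ or $y=\min(\Z\setminus J_k)$, and either gives $x>y$. For $k=s$ the condition on $B(J_s)$ is automatic once $A(J_s)$ is nonempty. \qed

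\medskip
\noindent{\bf Proof of Theorem \ref{E6}.} The affine diagram of $E_6$ has a center $o$ and three arms $o-m_k-e_k$, $k=1,2,3$. Take the word of period $12$ with
$$
(\kappa_1,\dots,\kappa_{12})=(o,m_1,m_3,e_1,\ o,m_2,m_1,e_2,\ o,m_3,m_2,e_3).
$$
By inspection it is minuscule. Its order is generated by
$$1\prec2\prec5,\qquad1\prec3\prec5,\qquad2\prec4\prec7$$
and their translates by multiples of $4$. Up to such a translation, every ideal contains $5$ but not $9$. It is then one of the nine ideals $I(i,j)$, $0\le i,j\le2$, consisting of $\Z_{\le3}\cup\{5\}$, the first $i$ elements of the chain $4\prec7$, and the first $j$ elements of the chain $6\prec8$.

Measure sizes from $\Z_{\le0}$, so that $I(i,j)$ has size $N=4+i+j$. Five of the nine ideals are not initial segments. For each of them $A=\{a\}$ and $B=\{b\}$ are singletons:
$$
\renewcommand{\arraystretch}{1.25}
\begin{array}{c|ccccc}
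(i,j)&(0,0)&(0,1)&(2,0)&(0,2)&(1,2)\\ \hline
N&4&5&6&\overline6&7\\
{[b,a]}&[4,5]&[4,6]&[6,7]&[4,8]&[7,8]
\end{array}
$$
The overline distinguishes the two ideals of size $6$. By Lemma \ref{two}, a part $J'$ with interval $[b',a']$ may follow a smaller part $J$ with interval $[b,a]$ exactly when $J\cup\{b\}\subseteq J'$ and $a'\notin J$.

This holds if $a<b'$. Conversely, if it holds then $b'\notin J\cup\{b\}$. From the table, this forces $a<b'$ unless, up to translation, $J=I(0,2)$ and $b'=7$. In that case $a'=8\in J$, which is not allowed. The condition is therefore $a<b'$.

The interval of an overlined part is $[N-2,N+2]$. That of a plain part is $[N-1,N+1]$ if $N\equiv1\pmod4$, and $[N,N+1]$ otherwise. Overlined parts have $N\equiv2\pmod4$, so $a<b'$ is the gap condition of the theorem with $r=2$. When sizes are measured from $I=I(i,j)$ instead, we obtain it with $r\equiv2-i-j\pmod4$.

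The smallest part must contain $I(i,j)$ and satisfy $a\notin I(i,j)$. In terms of $N$, this requires $N\ge5$ and the following:
$$
\begin{gathered}
5\text{ needs }i=j=0;\qquad 6\text{ needs }i\le1,\ j=0;\qquad\overline6\text{ needs }i=0,\ j\le1;\\
7\text{ needs }i,j\le1;\qquad 8,\ 9\text{ and }\overline{10}\text{ need }j\le1 .
\end{gathered}
$$
All other parts are allowed. Subtracting $4+i+j$ gives the excluded parts in the theorem.

It remains to find the products. Take vectors $\eps^k_i$, with $1\le k\le3$ and $0\le i\le2$, which are orthogonal for different $k$ and satisfy $(\eps^k_i,\eps^k_i)=\frac23$ and $(\eps^k_i,\eps^k_j)=-\frac13$ for $i\ne j$. Modulo $\delta$ we may take
$$
\alpha_{e_k}=\eps^k_0-\eps^k_1,\qquad\alpha_{m_k}=\eps^k_1-\eps^k_2,\qquad\alpha_o=\eps^1_2+\eps^2_2+\eps^3_2 .
$$
The $72$ roots are then $\eps^k_i-\eps^k_j$, of height $j-i$, and $\pm(\eps^1_i+\eps^2_j+\eps^3_k)$, of height $\pm(7-i-j-k)$, where heights are taken modulo $12$.

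The only maximal element of $I(0,2)$ is $8$, and the only minimal element of its complement is $4$. Its weight is therefore $\eps^1_0-\eps^2_0$. By Lemma \ref{weights}(i), the weight of $I(i,j)$ is $\eps^1_i-\eps^2_{2-j}$. The sixteen roots on which this takes the value $1$ are
$$
\eps^1_i-\eps^1_{i'},\qquad\eps^2_{2-j'}-\eps^2_{2-j},\qquad\eps^1_i+\eps^2_{2-j'}+\eps^3_k,\qquad-(\eps^1_{i'}+\eps^2_{2-j}+\eps^3_k),
$$
where $i',j',k\in\{0,1,2\}$, $i'\ne i$ and $j'\ne j$. Their heights modulo $12$ are
$$
i'-i,\qquad j'-j,\qquad5+j'-i-k,\qquad7+i'-j+k .
$$
Substituting these in \eqref{Pi} gives the nine products. For instance, when $(i,j)=(0,0)$ the heights $1,2,5,6,9,10$ occur twice, the heights $4,7,8,11$ occur once, and $3$ does not occur. \qed

\medskip
\noindent{\bf Proof of Theorem \ref{E7}.} The affine diagram of $E_7$ is a path $1-2-\cdots-7$ with a further vertex $*$ attached to $4$. Take the word of period $18$ with
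$$
(\kappa_0,\dots,\kappa_{17})=(*,2,1,3,2,4,3,5,4,\ *,6,7,5,6,4,5,3,4).
$$
Again it is minuscule by inspection. Translation by $9$ reflects the diagram, so it preserves $\prec$. All negative integers lie below $0$ in this order, and the elements above $9$ are the integers $x\ge14$. The other positive integers apart from $9$ form two chains,
$$
(X_1,\dots,X_6)=(2,4,6,8,12,13),\qquad(Y_1,\dots,Y_6)=(1,3,5,7,10,11).
$$
Here $X_k$ has vertex $k$ and $Y_k$ has vertex $k+1$, and the relations between the two chains are generated by $Y_k\prec X_k$. The ideals containing $0$ but not $9$ are thus the twenty-eight sets
$$
I_{ab}=\Z_{\le0}\cup\{X_1,\dots,X_{a-1}\}\cup\{Y_1,\dots,Y_{b-2}\}\qquad(1\le a<b\le8).
$$
Every ideal is a translate $I_{ab}+9t$. We take $I=I_{uv}$, so that this translate has size $9t+a+b-u-v$ when it contains $I$.

The initial segments correspond to $ab=12,13,23,24,34,35,45,46,56$. The other nineteen pairs are our colors, and for them we find
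$$
\begin{array}{c|cccccc}
ab&a\le4&57&58&67&68&78\\ \hline
A(I_{ab})&Y_{b-2}&10&11&12&11,12&13\\
B(I_{ab})&X_a&9&9&9,11&9&9
\end{array}
$$
Hence Lemma \ref{two} applies. Let $J=I_{cd}$, where $cd$ is any of the twenty-eight pairs, and let $J'=I_{ab}+9t$, where $ab$ is a color. We must decide when the following hold:
\begin{enumerate}
\item[(a)] $J\subseteq J'$ and $J'\setminus J$ meets $A(J')$;
\item[(b)] $J'\setminus J$ meets $B(J)$, where $cd$ is now also a color.
\end{enumerate}
The smallest part needs (a) with $cd=uv$, and two consecutive parts need both (a) and (b). Clearly (a) fails for $t<0$, and both hold for $t\ge2$.

Let $t=1$. Then (b) holds, since $J'\supset\Z_{\le9}$. The ideal $J'$ contains $10$ and $12$, because $b\ge4$. It contains $11$ if and only if $a\ge2$, and $13$ if and only if $a\ge3$. So $J\subseteq J'$ unless $d=8$ and $a=1$, or $cd=78$ and $a=2$. All elements of $A(J')$ exceed $13$, except when $ab=14$. In that case $A(J')=\{12\}$, and $12\in J$ if and only if $c\ge6$. Altogether, (a) fails exactly when $cd$ repels $ab$.

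Let $t=0$. Containment means $a\ge c$ and $b\ge d$. Given containment, the table shows that $J'\setminus J$ meets $A(J')$ if $b>d$. If $b=d$, it does so exactly when $a>\max(c,5)$. This gives the first line in the definition of $\Delta_0$. If $c\le4$, condition (b) says that $a>c$. If $c\ge5$, then since $9\notin J'$ it says that $cd=67$ and $b=8$. This gives the first two lines in the definition of $\Delta$.

When (a) holds for $t=0$, the pair $cd$ does not repel $ab$. The admissible values of $t$ are therefore those with $t\ge\Delta_0$ for the smallest part, and those with $t\ge\Delta$ for consecutive parts.

For the product, take vectors $\eps_1,\dots,\eps_8$ with $(\eps_i,\eps_i)=\frac78$ and $(\eps_i,\eps_j)=-\frac18$ for $i\ne j$. Modulo $\delta$ we may take $\alpha_k=\eps_k-\eps_{k+1}$ and $\alpha_*=\eps_5+\eps_6+\eps_7+\eps_8$. The $126$ roots are $\eps_i-\eps_j$, of height $j-i$, and $\eps_i+\eps_j+\eps_k+\eps_l$, of height $9-i-j-k-l$. Here the indices are distinct and heights are taken modulo $18$.

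The only maximal element of $I_{12}=\Z_{\le0}$ is $0$, and the only minimal element of its complement is $1$. Its weight is therefore $\eps_1+\eps_2$. By Lemma \ref{weights}(i), the weight of $I_{uv}$ is $\eps_u+\eps_v$. This takes the value $1$ exactly on the roots $\eps_u-\eps_k$, $\eps_v-\eps_k$ and $\eps_u+\eps_v+\eps_k+\eps_l$ with $k,l\notin\{u,v\}$. Now \eqref{Pi} is the stated product. \qed

\section{Partition Identities}

We begin by restoring the free parameters. Lemma \ref{sort} and \eqref{spec} give a common generalization of Theorems \ref{CL} and \ref{main}.

\begin{corollary}\label{param}
For any ideal $I$ of a minuscule word and any $n\ge0$, the arrangements satisfy
$$
\sum_wy^wq^{\maj w}=\Pi_{\mu_I}(q)\prod_{r=1}^n(-y_rq;q)_\infty .
$$
\end{corollary}

Theorem \ref{main} is the case $n=0$. Theorem \ref{CL} is the case of the word $\kappa_x=x\bmod3$ on the triangle, for which $\prec$ is the usual order.

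Next we account for the asymmetry. The longest element $w_0$ of the Weyl group of $\Phi$ changes the sign of every height, which proves the following.

\begin{corollary}\label{mirror}
We have $\nu_j(w_0\mu)=\nu_{h-j}(\mu)$. Thus every identity of Theorem \ref{main} has a companion, attached to the same minuscule word, whose product is obtained by changing the sign of every residue.
\end{corollary}

In Theorem \ref{E6} this pairs $(i,j)$ with $(2-j,2-i)$. The three fixed labels give the three symmetric products, and the other six fall into three pairs. In Theorem \ref{E7} it pairs $\{u,v\}$ with $\{9-v,9-u\}$. We record the four symmetric cases and one asymmetric pair.

\begin{corollary}
For the following values of $uv$, the partitions of Theorem \ref{E7} have the generating functions shown.
$$
\renewcommand{\arraystretch}{1.2}
\begin{array}{c|l}
18&1/[5,6,7,8,9,9,10,11,12,13]_{18}\\
27&1/[1,4,6,7,9,9,11,12,14,17]_{18}\\
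36&1/[1,2,5,6,9,9,12,13,16,17]_{18}\\
45&[6,12]_{18}/[2,3,3,4,8,9,9,10,14,15,15,16]_{18}\\
34&1/[2,3,4,5,7,11,12,13,16,17]_{18}\\
56&1/[1,2,5,6,7,11,13,14,15,16]_{18}
\end{array}
$$
\end{corollary}

Finally we turn to the spin weights $\frac12(\pm1,\dots,\pm1)$ of $D_\ell$. Here $h=2\ell-2$, and the roots are $\pm\eps_k\pm\eps_l$ for an orthonormal basis $\eps_0,\dots,\eps_{\ell-1}$ in which $\eps_k$ has height $k$. A spin weight takes the value $1$ on the roots whose two signs agree with its own. This gives an infinite family.

\begin{corollary}
Let $\ell\ge4$, and choose $x_k\in\{k,-k\}$ for $0\le k<\ell$. Then
$$
\frac{[1,2,\dots,2\ell-3]_{2\ell-2}}{\prod_{k<l}[x_k+x_l]_{2\ell-2}},
$$
with entries replaced by their least positive residues, is the generating function of one of the classes of partitions in Theorem \ref{main}.
\end{corollary}

\noindent{\bf Example.} Let $\ell=5$. The affine diagram has adjacent vertices $a$ and $b$, with leaves $a',a''$ and $b',b''$. A minuscule word is given by $(\kappa_0,\dots,\kappa_7)=(a,b',b,a',a,b'',b,a'')$. The ideals that are not initial segments are $\Z_{\le2k-1}\cup\{2k+1\}$ and $\Z_{\le2k}\cup\{2k+3\}$. There is one of each size, so no colors are needed. With sizes measured from $\Z_{\le0}$, Lemma \ref{two} says that parts differ by at least $2$ and odd parts by at least $4$. The parities are exchanged when $I$ has odd size. The ideals
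$$
\Z_{\le0},\qquad\Z_{\le1}\cup\{3\},\qquad\Z_{\le1},\qquad\Z_{\le0}\cup\{3\}
$$
give the reciprocals of $[1,5,6]_8$, $[2,3,7]_8$, $[1,4,7]_8$ and $[3,4,5]_8$, respectively. These are the two little G\"ollnitz identities and the two G\"ollnitz--Gordon identities.

\section{Concluding Remarks}

Together with \cite{BJM,Ro}, Theorem \ref{E6} shows that our nine classes of partitions are equinumerous with those of Kanade and Russell. This comparison goes through the products, and we have not found a direct bijection. Such a bijection, perhaps by an insertion of the kind used in \cite{AG,CL}, would turn Proposition \ref{hook} into a uniform proof of their nine identities. It would also be desirable to have $q$-hypergeometric series for the partitions of Theorem \ref{E7}, corresponding to the triple series of \cite{KR}.

Lemma \ref{sort} applies to other periodic posets, and one may ask which of them lead to products. The root systems $E_8$, $F_4$ and $G_2$ have no minuscule weights, so the present construction stops at $E_7$. Whether some replacement for minuscule words yields identities in these types remains open.

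\end{document}
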